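\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Sh}{\mathrm{Sh}}
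\newcommand{\St}{\mathrm{St}}
\newcommand{\SO}{\mathit{SO}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Galois representations for $F_4$]{Congruences of algebraic automorphic forms and Galois representations for $F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of type $F_4$ over a totally real field that is compact at every archimedean place. For all but finitely many primes $p$, we attach to each automorphic representation of $G$, and to each $p$-adic or mod $p$ Hecke eigensystem, a Galois representation with values in the dual group $F_4$. It matches the Satake parameters at a set of places of density one. No condition is imposed on the weight or on the ramification.

No form of $F_4$ has a Shimura variety. Congruences to forms that are Steinberg at a place above $p$, followed by a transfer to $E_6$, yield a representation of dimension $27$. Frobenius eigenvalues cannot tell whether it takes values in $F_4$ or in a group such as $\mathrm{PSp}_8$. We decide this by counting eigenforms of growing weight.
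\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Automorphic forms on a group that is compact at infinity are functions on finite sets, yet their Hecke eigenvalues should come from Galois representations into the dual group. This was predicted by Gross \cite{Gro98,Gro99} and is a case of the conjecture of Buzzard and Gee \cite{BG}. The known constructions start from the cohomology of a Shimura variety and reach further forms by functoriality and by congruences. Fintzen and Shin \cite{FS}, following Scholze \cite{Sch} and Emerton--Pa\v{s}k\=unas \cite{EP}, supplied congruences for all such groups. They proved that the forms which are supercuspidal at $p$ are dense in the big Hecke algebra, and proposed this as a tool for constructing Galois representations. Their own application is to unitary groups, where the representations were already known.

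In this paper we carry out a construction of this kind for $F_4$, one of the three types $G_2$, $F_4$, $E_8$ without Shimura varieties. For $G_2$, a theta correspondence leads to Siegel modular varieties \cite{GS,KrS}. For $F_4$ we know of no earlier construction, apart from forms that are explicit lifts from smaller groups.

\medskip\noindent\textbf{Global results}

Let $F$ be a totally real field with absolute Galois group $\Gamma_F$. Let $G$ be the $F$-group of type $F_4$ with $G(F\otimes_\Q\mathbb R)$ compact, and let $\hat G$ be its dual group, again of type $F_4$. Fix a prime $p$ and a tame level $U^p$, and write $\T$ for the big Hecke algebra (\S\ref{ss:density}). Every automorphic representation of $G(\A_F)$ with $U^p$-fixed vectors, whatever its weight and its components at $p$, defines a point $x:\T\to\Qb$. A point has a Satake parameter $c_v(x)$ at almost every place $v$.

\begin{thmx}[Theorem \ref{thm:main}]\label{thm:A}
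There is a constant $p_0$, depending only on $F$, with the following property. For every prime $p>p_0$ and every $U^p$ there is a set $\Sigma$ of places of $F$ of density one such that each point $x:\T\to\Qb$ has a continuous representation
$$\rho_x:\Gamma_F\to\hat G(\Qb),$$
unramified at almost all places, with $\rho_x(\Frob_v)^{\mathrm{ss}}$ conjugate to $c_v(x)$ for all $v\in\Sigma$. The same holds with $\Fb_p$ in place of $\Qb$.
\end{thmx}

This is less than the full conjecture in three respects. We give no value for $p_0$. The set $\Sigma$ should contain all unramified places. We also do not determine $\rho_x$ at the ramified places or at $p$. For smaller primes we obtain a linear representation. Let $r$ be the sum of the trivial and the $26$-dimensional representations of $\hat G$.

\begin{thmx}[Theorem \ref{thm:27}]\label{thm:B}
For every $p\ge5$ there is a continuous $27$-dimensional determinant of $\Gamma_F$ with values in $\T$ whose characteristic polynomial at $\Frob_v$ is $\det(X-r(c_v))$ for a set of $v$ of density one.
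\end{thmx}

Theorem \ref{thm:A} is not a formal consequence of Theorem \ref{thm:B}. The group $E_6\subset\mathrm{GL}_{27}$ contains a copy of $\mathrm{PSp}_8$ which shares a maximal torus with $F_4$. These two subgroups have the same characteristic polynomials, although $\mathrm{PSp}_8$ acts irreducibly. Excluding it and its relatives is the main difficulty.

\medskip\noindent\textbf{Local results}

Our tool concerns the algebraic representations $V_\lambda$ of $G(F\otimes\Q_p)$. Let $P$ be a compact open subgroup. Its Iwasawa algebra acts on each $V_\lambda$. For suitable $P$ so does a larger ring $\tilde D(P)$, obtained by passing to rigid analytic distributions and adjoining the coordinates of $\lambda$.

\begin{thmx}[Theorem \ref{thm:approx}]\label{thm:C}
Let $A$ be a matrix with $s$ columns over the Iwasawa algebra of $P$, or over $\tilde D(P)$ if $p$ is large. Then $\dim\ker(A\,|\,V_\lambda^s)/\dim V_\lambda$ converges in mean to a constant as $\lambda$ grows.
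\end{thmx}

What matters to us is that the limit does not depend on the parity of $\lambda$. Results of this type in growing level appear in \cite{CE}, and in growing weight for products of $\mathrm{SL}_2$ in \cite{Fu}. The ring $\tilde D(P)$ is modelled on the affinoid enveloping algebras of \cite{AW}.

\medskip\noindent\textbf{From the local results to the global results}

Theorem \ref{thm:C} first shows that the forms which are Steinberg at a place above $p$ are dense in $\T$. We use them in place of the supercuspidal forms of \cite{FS} because a Steinberg component makes the trace formula stable, as in \cite{Kot,Lab,KrS}. Such forms transfer to a group of type $E_6$ with a compact Shimura variety. We prove the congruence relation for this variety at large split primes, following the strategy of \cite{Bul,Wed,Lee} on the integral models of Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}. (A general theory of Hecke correspondences on these models, by Lee and Madapusi, is announced in \cite{MY}. We do not use it.) An argument with monodromy groups, in the spirit of \cite{Nek}, then gives Theorem \ref{thm:B}.

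If the generic monodromy group of a component of $\T$ is not contained in $F_4$, it has a connected double cover. The obstruction to lifting a local Galois representation to this cover is constant on the component. At a crystalline point it is a parity of the Hodge--Tate cocharacter, as Wintenberger \cite{Win} discovered. So the position of that cocharacter within its Weyl orbit would be constrained by the parity of the weight. By Sen theory this position is detected by matrices over $\tilde D(P)$, and Theorem \ref{thm:C} rules out such a constraint.

\section*{Guide for the reader}

Sections \ref{s:mult} and \ref{s:transfer} and \S\ref{ss:congruence} are independent of each other. Everything we need from the trace formula and from geometry is collected in Proposition \ref{prop:module}. A reader who accepts it can go from Section \ref{s:mult} straight to Section \ref{s:galois}, where the parity argument is in \S\ref{ss:parity}. Only regular elliptic terms of trace formulas for compact quotients occur, so nothing depends on a weighted fundamental lemma.

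\section*{Notation and Conventions}

The group $G$ is simply connected and adjoint, and it is split at every finite place. We fix a reductive model over $\cO_F$. Let $\hat T\subset\hat G$ be a maximal torus, with roots $\Phi$ and Weyl group $W$. The weights of $r$ are the $24$ short roots, and zero with multiplicity three. The short roots span $X^*(\hat T)$ and form a root system of type $D_4$ whose full automorphism group is $W$. Frobenius elements are geometric. Since $-1\in W$, this choice and the sign of Hodge--Tate weights do not affect the theorems.

Throughout, $p\ge5$ and an isomorphism $\Qb\simeq\mathbb C$ is fixed. The finite extension $L/\Q_p$ contains $\sqrt p$ and all conjugates of $F$. It has ring of integers $\cO$ and residue field $k$. We write $L[[P]]=\cO[[P]][1/p]$.

A \emph{weight} is a tuple $\lambda=(\lambda_\tau)_{\tau:F\to\Qb}$ of dominant elements of $X_*(\hat T)$, and $V_\lambda$ is the representation of $G(F\otimes\Q_p)$ over $L$ with this highest weight. Let $\delta\in X_*(\hat T)$ be half the sum of the positive roots of $G$. We call $\lambda$ \emph{generic} if, for each $\tau$, the weight $\lambda_\tau$ is regular, $\lambda_\tau+\delta$ takes distinct values on the short roots, and every cocharacter with the same set of values is $W$-conjugate to it. A permutation of the short roots that is linear lies in $W$. Hence the non-generic weights lie in finitely many affine hyperplanes.

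\section{Multiplicities in growing weight}\label{s:mult}

\subsection{Kernels of $p$-adic distributions}

Put $d=52[F:\Q]$ and fix a norm on the weights. For functions $a,b$ of the weight, write $a\approx b$ if
$$\sum_{|\lambda|\le n}|a(\lambda)-b(\lambda)|\dim V_\lambda=o(n^d).$$
By Weyl's dimension formula, $\sum_{|\lambda|\le n}(\dim V_\lambda)^2$ has exact order $n^d$. This remains true when $\lambda$ is confined to a coset of a sublattice of finite index. The non-generic weights contribute $o(n^d)$.

Let $K_0=G(\cO_F\otimes\Z_p)$ and let $K$ be the kernel of reduction modulo $p$, a uniform group of dimension $d$. Its Lie lattice is spanned by nilpotent elements, namely multiples of the root vectors $e_\alpha$ and of their conjugates $e_\alpha-h_\alpha-e_{-\alpha}$. So $K$ has an ordered basis $g_1,\dots,g_d$ of unipotent elements. Put $b_i=g_i-1$ and $b^\alpha=b_1^{\alpha_1}\cdots b_d^{\alpha_d}$. By unipotence there is an integer $c$ such that $b^\alpha$ kills $V_\lambda$ whenever $|\alpha|>c|\lambda|$.

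Let $D$ be the completion of $L[[K]]$ for the norm $\|\sum a_\alpha b^\alpha\|=\sup|a_\alpha|p^{-|\alpha|/2}$. It acts continuously on each $V_\lambda$. By \cite[Thm.~4.5]{ST} it is a Noetherian domain, and its unit ball $D^\circ$ has reduction the commutative ring $k[X_1,\dots,X_d]$, where $X_i$ is the class of $b_i/\sqrt p$.

\begin{lemma}\label{lem:kernel}
If $a\in D$ is nonzero, then $\dim\ker(a\,|\,V_\lambda)\approx0$.
\end{lemma}

\begin{proof}
Scale $a$ to have norm one. Consider the continuous functionals $\xi\mapsto\langle v^*,\xi v\rangle$ on $D$, where $|\lambda|\le n$, $v\in\ker(a\,|\,V_\lambda)$ and $v^*\in V_\lambda^*$. The $V_\lambda$ are absolutely irreducible and pairwise non-isomorphic on $K$. So these functionals span a space of dimension $\sum_{|\lambda|\le n}\dim V_\lambda\dim\ker(a\,|\,V_\lambda)$. They vanish on $Da$, and on $b^\alpha$ for $|\alpha|>cn$. The reduction of the unit ball of this space therefore embeds in the dual of $k[X_1,\dots,X_d]/(\bar a,(X_1,\dots,X_d)^{cn+1})$. As $\bar a\ne0$, this has dimension $O(n^{d-1})$.
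\end{proof}

Let $\mathfrak g$ be the Lie algebra of $K_0$ with scalars extended to $L$. The logarithms of the $g_i$ give a map $U(\mathfrak g)\to D$. Let $\cP$ be the $L$-algebra of polynomial functions of the weight. We embed the center $Z$ of $U(\mathfrak g)$ in $\cP$ by its action on the $V_\lambda$. Its image consists of the Weyl-invariant polynomials in $(\lambda_\tau+\delta)_\tau$. For $K\subset P\subset K_0$ put
$$\tilde D(P)=\big(D\otimes_{L[[K]]}L[[P]]\big)\otimes_Z\cP .$$
This is a crossed product of $\tilde D(K)=D\otimes_Z\cP$ by $P/K$. It acts on $V_\lambda$, with $\cP$ acting by evaluation at $\lambda$.

\begin{theorem}\label{thm:approx}
Let $R$ be one of the following rings:
\begin{enumerate}
\item $L[[P]]$, for any compact open subgroup $P\subset G(F\otimes\Q_p)$;
\item $\tilde D(P)$, for $K\subset P\subset K_0$, where $p$ is unramified in $F$ and exceeds an absolute constant.
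\end{enumerate}
For every matrix $A$ over $R$ with $s$ columns there is $\kappa\in\Q$ with $\dim\ker(A\,|\,V_\lambda^s)\approx\kappa\dim V_\lambda$.
\end{theorem}

\begin{proof}
In case (1) let $D'=L[[K']]$, where $K'\subset K$ is a uniform open normal subgroup of $P$. In case (2) let $D'=D$. Let $Q$ be the division ring of fractions of $D'$. Then $R$ is finite free over $D'$, and $R_Q=Q\otimes_{D'}R=R\otimes_{D'}Q$ is its Artinian ring of fractions.

\smallskip\noindent\textbf{Step 1. The ring $R_Q$ is simple.}
Since $G$ is adjoint, $P$ has no nontrivial finite normal subgroup. So $k[[P]]$ is prime by \cite[Thm.~A]{AB}, and hence so is $L[[P]]$. This settles case (1).

In case (2), note that $\|\log g_i-b_i\|<\|b_i\|$ because $p\ge5$. This identifies the reduction of $D^\circ$ with $\mathrm{Sym}(\mathfrak g_k)$, compatibly with the action of $P$. Give $\cP$ the integral structure $\cP^\circ$ generated by $\sqrt p$ times the coordinates of the $\lambda_\tau+\delta$, and put $Z^\circ=Z\cap\cP^\circ$. For large $p$, the theorems of Chevalley and Harish-Chandra hold integrally. Thus $\cP^\circ$ is free over $Z^\circ$, and $Z^\circ$ lies in $D^\circ$ and reduces to the invariants of $\mathrm{Sym}(\mathfrak g_k)$. The reduction of $D^\circ\otimes_{Z^\circ}\cP^\circ$ is then the coordinate ring of the fiber product of $\mathfrak g_k^*$ and a Cartan subspace over the adjoint quotient. For large $p$ this is a domain.

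So $\tilde D(K)$ has a multiplicative norm with values in $|L|$, and its division ring of fractions has a commutative residue field. Inner automorphisms act trivially on that field, whereas $P/K$ acts faithfully. A crossed product of a division ring by a finite group of outer automorphisms is simple.

\smallskip\noindent\textbf{Step 2. Comparison with a free module.}
The kernel in question is $\mathrm{Hom}_R(N,V_\lambda)$, where $N$ is the module presented by $A$. By Step 1, $Q\otimes_{D'}N^a\simeq R_Q^b$ for some $a\ge1$ and $b\ge0$. Clearing denominators gives maps $R^b\to N^a$ and $N^a\to R^b$ whose cokernels are torsion over $D'$. Such a cokernel $N'$ is a quotient of a finite sum of modules $D'/D'a_i$ with $a_i\ne0$, so $\dim\mathrm{Hom}_R(N',V_\lambda)\approx0$ by Lemma \ref{lem:kernel}. Left exactness of $\mathrm{Hom}$, applied to both maps, proves the theorem with $\kappa=b/a$.
\end{proof}

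\subsection{Density of Steinberg points in the Hecke algebra}\label{ss:density}

Let $S$ be a finite set of places, containing those above $2p\infty$, outside which $U^p=\prod U_v$ is hyperspecial. We shrink $U^p$ so that one factor is torsion free. Then every compact open $P\subset G(F\otimes\Q_p)$ acts freely on $Y=G(F)\backslash G(\A_F^\infty)/U^p$. Let $\cA_\lambda(P)$ be the space of $P$-equivariant maps $Y\to V_\lambda\otimes_L\Qb$. It is a sum of $s=|Y/P|$ copies of $V_\lambda\otimes\Qb$, and the spherical Hecke operators outside $S$ act on it by matrices over $\cO[P]$ independent of $\lambda$.

The closure in $M_s(\cO[[P]])$ of the $\cO$-algebra they generate is the big Hecke algebra $\T$ of \cite[\S3.4]{FS}. It is a profinite ring of endomorphisms of the completed homology $\cO[[Y]]$, and does not depend on $P$. A \emph{point} is a continuous $\cO$-algebra map $x:\T\to\Qb$. For $v\notin S$, let $P_v(X)\in\T[X]$ be the polynomial with Satake transform $\det(X-r(c_v))$.

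Fix a place $u\mid p$ with residue cardinality $q_u$, and put
$$\eta=5/(q_u+1)<1.$$
Let $P_{\mathrm{Iw}}\subset K_0$ be Iwahori at $u$ and hyperspecial at the other places above $p$, and write $\cA_\lambda=\cA_\lambda(P_{\mathrm{Iw}})$. The five simple affine reflections at $u$ give parahoric subgroups $P^{(i)}$ containing $P_{\mathrm{Iw}}$ with index $q_u+1$. Let $\cA_\lambda^{\St}$ be the common kernel of the trace maps $\cA_\lambda\to\cA_\lambda(P^{(i)})$. A \emph{Steinberg point of weight $\lambda$} is an eigensystem occurring in $\cA_\lambda^{\St}$. The Iwahori--Hecke algebra at $u$ acts on this space by the sign character. So such a point comes from an automorphic representation of weight $\lambda$ that is Steinberg at $u$, and unramified outside $S$ and at the other places above $p$.

\begin{proposition}\label{prop:density}
Let $T\in\T$ be nonzero.
\begin{enumerate}
\item There is $\beta>0$ with $\dim T\cA_\lambda(P)\approx\beta\,|Y/P|\dim V_\lambda$ for all $P$.
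\item The codimension of $T\cA_\lambda\cap\cA_\lambda^{\St}$ in $T\cA_\lambda$ is bounded by a function $\approx\eta\dim T\cA_\lambda$. In particular $x(T)\ne0$ for some Steinberg point $x$ of generic weight.
\item The ring $\T$ is reduced. It has finitely many minimal primes, and each is the annihilator of an element.
\item A nonzero spherical Hecke operator at a place $v\notin S$ is not a zero divisor in $\T$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply Theorem \ref{thm:approx}. Its proof identifies $\beta$ as the ratio of the ranks of $T\cO[[Y]]$ and $\cO[[Y]]$ over $L[[K']]$. This is independent of $P$, and is positive because $\cO[[Y]]$ is free.

(2) The codimension is at most $\sum_i\dim T\cA_\lambda(P^{(i)})$. Now use (1).

(3) The algebra $\T$ acts semisimply on each $\cA_\lambda$, and faithfully on their sum by (1). So it is reduced. As a subring of a Noetherian ring it satisfies the ascending chain condition on annihilators. For a reduced commutative ring this implies the remaining assertions.

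(4) Let $h$ be the operator. The trace of a power of $h^*h$ on $\cA_\lambda$ is a fixed finite combination of values $\tr(\gamma\,|\,V_\lambda)$ with $\gamma\in G(F)$. For $\gamma\ne1$ such a value is $o(\dim V_\lambda)$. Hence the distribution of the eigenvalues of $h^*h$ converges to the image of the spherical Plancherel measure, which has no atom at zero. Thus $\dim\ker(h\,|\,\cA_\lambda)\approx0$, and $hT=0$ would contradict (1).
\end{proof}

\section{Transfer of automorphic forms with a Steinberg component}\label{s:transfer}

\subsection{A simple stable trace formula}

Let $\theta$ be the pinned involution of the split adjoint group $E_6$. Its fixed group is the split $F_4$. Given a CM quadratic extension $E/F$, twist by the cocycle in $F_4\times\langle\theta\rangle$ defined by $G$ and $E$. The result is an adjoint group $H$, compact at infinity and quasi-split at all finite places, with $H^\theta=G$.

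For a real place $\tau$ there is an inner form $H_\tau$ which is $E_{6(-14)}$ at $\tau$ and is isomorphic to $H$ everywhere else. Indeed $H^1(F,H_{\mathrm{sc}})=\prod_{v\mid\infty}H^1(F_v,H_{\mathrm{sc}})$, and the center of $H_{\mathrm{sc}}$ has odd order.

Let $(\bH,\theta)$ be one of the following anisotropic groups with an automorphism:
\begin{enumerate}
\item[(a)] $(G,1)$;
\item[(b)] $(H,1)$ or $(H_\tau,1)$, where $F\ne\Q$;
\item[(c)] $(H,\theta)$;
\item[(d)] $\mathrm{Res}_{F_1/F}G$ with its Galois involution, for a totally real quadratic extension $F_1/F$.
\end{enumerate}
A semisimple element of the coset $\bH\theta$ is \emph{strongly regular} if its centralizer $I$ in $\bH$ is a torus. Let $c$ be a strongly regular geometric conjugacy class defined over $F_v$. We write $\SO_c(f_v)$ for the sum of the orbital integrals of $f_v$ over the $\bH(F_v)$-orbits in $c(F_v)$. Globally we use Tamagawa measures.

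At $u$ we always use the Lefschetz function $f_u$ of \cite{Kot}, \cite[\S8]{BLS} and \cite[\S3.9]{Lab}. Its orbital integral at a strongly regular element is $\vol(I(F_u))^{-1}$ if $I$ is anisotropic over $F_u$, and zero otherwise. Its trace is the Lefschetz number of $\theta$ on continuous cohomology. An irreducible unitary representation of a simple $p$-adic group with nonzero cohomology is trivial or Steinberg. In an automorphic representation of nonzero weight, the trivial case is excluded by strong approximation.

\begin{lemma}\label{lem:stable}
Let $f=\bigotimes f_v$ be a test function on $\bH(\A_F)\theta$. Suppose that $f_u$ is the Lefschetz function and that some $f_v$ has strongly regular support. Then
$$\tr\big(f\,|\,L^2(\bH(F)\backslash\bH(\A_F))\big)=\sum_c\prod_v\SO_c(f_v),$$
where $c$ runs over the strongly regular geometric classes defined over $F$.
\end{lemma}

\begin{proof}
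The trace is the sum of $\vol(I(F)\backslash I(\A_F))O_\gamma(f)$ over the rational conjugacy classes $\gamma$. On either side, only those $c$ contribute which have points everywhere locally and whose torus $I$ is anisotropic at $u$. Fix such a $c$. Let $I_{\mathrm{sc}}$ be the identity component of the preimage of $I$ in $\bH_{\mathrm{sc}}$. It maps isomorphically to $I$ except in case (b). There $X_*(I)/X_*(I_{\mathrm{sc}})$ has order $3$, with nontrivial Galois action.

We first show that $c(F)\ne\emptyset$. A homogeneous space of a simply connected group whose stabilizer is a torus with vanishing $\ker^2$ satisfies the Hasse principle \cite[\S7]{Bor}. The group $\ker^2(F,I_{\mathrm{sc}})$ vanishes because $I_{\mathrm{sc}}$ is anisotropic at $u$. This suffices except in case (c).

In case (c), $\theta$ inverts the center $\mathcal Z$ of $H_{\mathrm{sc}}$. So the preimage of $c$ in $H_{\mathrm{sc}}\theta$ is a single class, with stabilizer $I_{\mathrm{sc}}$, and we apply the Hasse principle to it. It has local points: if $h\theta\in c(F_v)$, its conjugate $h^2\theta(h)^{-1}\theta$ has class $3[h]=0$ in $H^1(F_v,\mathcal Z)$, and therefore lifts.

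Now fix a base point in $c(F)$. The adelic orbits are indexed by $\bigoplus_v\mathfrak D_v$, where $\mathfrak D_v=\ker(H^1(F_v,I)\to H^1(F_v,\bH))$. By Tate--Nakayama duality and the Hasse principle for $\bH$, an orbit meets $c(F)$ exactly when its image in the finite group $X_*(I)_{\Gamma_F}$ vanishes. It then contains $|\ker^1(F,I)|$ rational classes.

The set $\mathfrak D_u$ is the image of $H^1(F_u,I_{\mathrm{sc}})=X_*(I_{\mathrm{sc}})_{\Gamma_{F_u}}$. So it is a group, and it surjects onto $X_*(I)_{\Gamma_F}$. The orbital integrals of $f_u$ are constant on $\mathfrak D_u$. Hence $c$ contributes
$$\frac{\vol(I(F)\backslash I(\A_F))\,|\ker^1(F,I)|}{|X_*(I)_{\Gamma_F}|}\prod_v\SO_c(f_v)$$
to the trace. The fraction equals $1$ by Ono's formula.
\end{proof}

\subsection{Transfer to $E_6$ and base change}

In cases (c) and (d), let $T_H$ be a $\theta$-stable maximal torus belonging to a pinning. Its coinvariants $(T_H)_\theta$ are identified with a maximal torus of $G$, dually to the embedding of $\hat G$ in $\hat\bH$ as the fixed group. The geometric semisimple classes of $\bH\theta$ and of $G$ are both parametrized over $F$ by $(T_H)_\theta/W$ \cite[\S3]{KoS}. Strongly regular classes correspond. Their centralizers are related by a form of the isogeny $T_H^\theta\to(T_H)_\theta$, whose kernel $\mathcal E$ has $2$-power order. We transport measures along this isogeny.

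The weights of $G$ are the $\theta$-invariant weights of $\bH$. In case (c), both $27$-dimensional irreducible representations of $\hat H$ restrict to $r$.

\begin{proposition}\label{prop:transfer}
Let $\pi$ be an automorphic representation of $G(\A_F)$ of weight $\lambda\ne0$ which is Steinberg at $u$. Let $\bH$ be as in \textup{(c)} or \textup{(d)}. Let $S_1$ be a finite set of places containing those above $2\infty$ and those where $\pi$ or the quadratic extension ramifies. Assume that it also contains a split place $v_0$ where $\pi$ is unramified.

Then $\bH(\A_F)$ has an automorphic representation $\Pi$ of weight $\lambda$ which is Steinberg at $u$ and unramified outside $S_1$, with Satake parameters the images of those of $\pi$.
\end{proposition}

\begin{proof}
We construct $f$ on $G(\A_F)$ and $\tilde f$ on $\bH(\A_F)\theta$ with $\SO_c(\tilde f_v)=C_v\SO_c(f_v)$ for all strongly regular $c$. The constants $C_v$ will be nonzero, and equal to $1$ outside $S_1$ for the unramified measures.

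\emph{Places outside $S_1$.} Let $\tilde f_v$ be any spherical function and $f_v$ its image under the map of Hecke algebras. The matching is the fundamental lemma for the full spherical algebra. This is \cite{Clo} in case (d), and \cite{LMW,LW}, based on \cite{Ngo,Wal}, in case (c). In the latter case the transfer factor of \cite{KoS} is $1$. Indeed the endoscopic element is trivial, every restricted root is reduced and comes from $G$, and the $L$-embedding is that of the fixed group, so each of its terms is trivial.

\emph{Real places.} Take the conjugates of the character and of the twisted character of highest weight $\lambda$. They agree on corresponding classes by Jantzen's twisted character formula \cite{Jan}. On both sides the classes with real points come from the compact part of $(T_H)_\theta$, and each consists of one orbit.

\emph{The place $u$.} Take the Lefschetz functions. If $I$ is anisotropic over $F_u$, then $H^2(F_u,I)=0$ and $c$ has points on both sides \cite[\S7]{Bor}. Each stable integral is $|H^1(F_u,I)|/\vol(I(F_u))$ for the relevant torus. By the cohomology sequence of the isogeny, their ratio is given by the local Euler characteristic of $\mathcal E$, which does not depend on $c$.

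\emph{The place $v_0$.} Let $f_{v_0}$ be the characteristic function of $JtJ$, where $J$ is an Iwahori subgroup and $t$ is a strictly dominant element of the split torus. Its support consists of regular split elements. Their classes have points in $\bH(F_{v_0})\theta$, since $(1-\theta)T_H$ is a split torus there. The map from strongly regular elements to classes is a submersion. So a matching $\tilde f_{v_0}$ with strongly regular support exists.

\emph{The other places.} Let $f_v$ be the characteristic function of a small congruence subgroup fixing a nonzero vector of $\pi_v$, and view it on the Lie algebra. Its stable orbital integrals are matched by those of a function $\phi$ on $\mathrm{Lie}\,\bH^\theta$, which we may take supported in a small invariant neighborhood of $0$. In case (d) this is a dilation. In case (c) it is non-standard transfer \cite[\S1.8]{Wal}, a theorem by \cite{Ngo}. Harish-Chandra descent at $\theta$ gives $\tilde f_v$, supported on conjugates of the elements $\exp(X)\theta$, whose orbital integrals there are those of $\phi$. The orbits in the stable classes of $X$ and of $\exp(X)\theta$ are both indexed by $H^1(F_v,I)$, so the stable integrals match.

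By Lemma \ref{lem:stable}, the traces of $f$ and $\tilde f$ agree up to a nonzero constant. Both are finite combinations of characters of the spherical algebra of $\bH$ outside $S_1$. On the side of $G$, the coefficient of the character defined by $\pi$ is a nonzero multiple of the trace of $[JtJ]$ on a nonzero finite-dimensional space. These operators are invertible and multiplicative in $t$, so the trace is nonzero for some $t$. Hence the character occurs on the side of $\bH$, in a representation with nonzero twisted trace at $u$ and at infinity. This is $\Pi$.
\end{proof}

\subsection{Transfer to the Hermitian form}

Assume that $F\ne\Q$ and that $\lambda$ is generic, and let $\Pi$ be as above in case (c). Choose a place $v_1\notin S_1$ split in $E$. Choose a level $\sK^u$ away from $u$ which fixes a nonzero vector of $\Pi$, is Iwahori at $v_1$, and is hyperspecial outside $S_1\cup\{v_1\}$.

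The group $H_\tau(F\otimes\mathbb R)$ has $27$ discrete series $\omega$ with the infinitesimal character of $\Pi_\infty$. As the weight is regular, no other irreducible unitary representation has this infinitesimal character \cite{SR}. Let
$$m(\omega)=\sum_{\Pi'}\dim(\Pi'^{\infty,u})^{\sK^u}.$$
The sum runs, with multiplicity, over the automorphic representations of $H_\tau$ which are $\omega$ at infinity, Steinberg at $u$, and isomorphic to $\Pi$ outside $S_1\cup\{v_1\}$.

\begin{lemma}\label{lem:JL}
The integer $m(\omega)$ is positive and independent of $\omega$.
\end{lemma}

\begin{proof}
The stable orbital integrals of a pseudocoefficient of $\omega$ do not depend on $\omega$. Up to a nonzero constant they equal those of the conjugate character of $\Pi_\infty$ on the compact form. Apply Lemma \ref{lem:stable} to $H$ and $H_\tau$ with the same functions at the finite places, taking $[JtJ]$ at $v_1$ with $t$ strictly dominant. After separating Hecke characters we get an identity between finite sums of characters evaluated at $t$. It holds on a semigroup that generates the cocharacter lattice, hence also at $t=1$. Thus $m(\omega)$ is a fixed nonzero multiple of the corresponding number for $H$, which is positive.
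\end{proof}

\section{Cohomology of Shimura varieties of type $E_6$}

\subsection{Integral models}

Let $F\ne\Q$ and extend $\tau$ to $E$. The group $\mathrm{Res}_{F/\Q}H_\tau$ has a Shimura datum with reflex field $\tau(E)\simeq E$. We denote its cocharacter by $\mu$. The varieties $\Sh_\sK$ are projective of dimension $16$.

Fix a neat level $\sK^\circ$. By \cite{BST,MY} there is $q_0$ such that the following holds for every prime $q>q_0$, every place $w\mid q$ of $E$, and every $\sK\subset\sK^\circ$ with $\sK_q=\sK_q^\circ$.

\begin{enumerate}
\item[(M1)] $\Sh_\sK$ has a smooth projective model $\cS$ over $\cO_{E_w}$ with ample canonical bundle. Its completion has a formally \'etale map to the stack of apertures of \cite{GM}, whose \'etale realization is the $q$-adic tower. In particular the automorphic local systems are crystalline. The special fiber carries an $F$-crystal with group structure, whose isocrystal at a point is $D_{\mathrm{cris}}$ of any lift. The canonical bundle is the determinant of $\mathrm{Fil}^1$ of the adjoint bundle.
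\item[(M2)] The maps to the stacks of truncated apertures are smooth.
\item[(M3)] If $E_w=\Q_q$, the ordinary locus is dense, and the canonical lift of an ordinary point $x\in\cS(\Fb_q)$ is a special point. Inertia at this lift acts through the cyclotomic character followed by a cocharacter $\nu$, defined over $\Q_q$ and conjugate to $\mu^{\pm1}$. The monodromy of the tower over $\hat\cO_{\cS,x}[1/q]$ contains an open subgroup of $N(\Q_q)$, where $N$ is the unipotent radical of a parabolic subgroup whose Levi factor is the centralizer of $\nu$.
\end{enumerate}

The last sentence is Serre--Tate theory. Over the ordinary locus the aperture reduces to that parabolic subgroup. By formal \'etaleness, the lifts of $x$ to the Witt ring $\mathbb W(\Fb_q)$ realize all Kummer classes of principal units with values in $\mathrm{Lie}\,N$. At a lift with $\Z_q$-independent coordinates, inertia already contains an open subgroup of $N(\Q_q)$.

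\subsection{The congruence relation}\label{ss:congruence}

\begin{proposition}\label{prop:ES}
In this situation suppose that $q\ne p$ and $E_w=\Q_q$, and let $v$ be the place of $F$ below $w$. For one of the two $27$-dimensional irreducible representations $r'$ of $\hat H$, the Hecke polynomial $Q_v(X)$ with Satake transform $\det(X-q^8r')$ has the following property. The operator $Q_v(\Frob_w)$ is nilpotent on the cohomology of $\Sh_{\sK,\overline E}$ with coefficients in any $p$-adic automorphic local system.
\end{proposition}

\begin{proof}
Let $\sH$ be the split group $H_\tau\otimes F_v$ over $\Q_q$. The cocharacter $\mu$ is trivial on the other factors at $q$, so we only consider crystals with $\sH$-structure. For an isocrystal $b$, let $X_\mu(b)$ be the affine Deligne--Lusztig variety parametrizing the crystals of the relevant type inside it. Let $\cC$ be the normalization of $\cS\times\cS$ in a Hecke correspondence at $v$, with projections $p_1,p_2$. It is flat over $\Z_q$ and finite over $\cS\times\cS$.

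By flatness, any point $z$ of the special fiber of $\cC$ lifts to a complete discrete valuation ring of mixed characteristic whose residue field is the perfection of a finite extension of $k(z)$. The two rational Galois representations at this lift are isomorphic. So the isocrystals at $p_1(z)$ and $p_2(z)$ are isomorphic over that residue field.

\smallskip\noindent\textbf{Step 1. The fiber of $p_1$ over a point with isocrystal $b$ has dimension at most $\dim X_\mu(b)$.}
Let the point be defined over an algebraically closed field $k_0$, and suppose that a component of the fiber has larger dimension. By the preceding paragraph, the second crystal at its generic point defines a point of $X_\mu(b)(k')$, where $k'$ is the perfection of a finite extension of the function field. For dimension reasons this point is defined over an algebraically closed field $k_1$ with $k_0\subset k_1\subset\overline{k'}$, over which $\overline{k'}$ has transcendence degree one.

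We obtain a smooth projective curve $C$ over $k_1$ and a nonconstant map $p_2:C\to\cS$. The adjoint crystal on $C$ has constant Newton polygon. Over the perfection of $k_1(C)$ it has an isomorphism $\psi$ to a constant crystal.

Let $B$ be the perfection of a completed local ring of $C$. A crystal with constant Newton polygon becomes isogenous to a constant one over $B$ \cite[\S2.7]{Kat}, and maps between constant isocrystals are constant. Hence $\psi$ and $\psi^{-1}$ have entries in $\mathbb W(B)[1/q]\cap\mathbb W(\mathrm{Frac}\,B)=\mathbb W(B)$. So $\psi$ trivializes the adjoint bundle and its Hodge filtration on the perfection of $C$. The canonical bundle of $\cS$ then has degree zero on $C$, contradicting ampleness.

\smallskip\noindent\textbf{Step 2. Each component of the special fiber of $\cC$ dominates a component of the special fiber of $\cS$.}
Over perfect rings, truncated apertures are truncated displays \cite{GM}. So by (M2), the Newton stratum of $b$ has the same codimension as the class of $b$ has in the double coset of type $\mu$ in the Witt vector loop group. Write $\nu_b$ for the Newton point and $\delta_\sH$ for half the sum of the positive roots. That codimension is $\langle2\delta_\sH,\mu-\nu_b\rangle-\dim X_\mu(b)$ by \cite[Thm.~2.23]{He}, and
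$$\dim X_\mu(b)=\langle\delta_\sH,\mu-\nu_b\rangle-\tfrac12\mathrm{def}(b)$$
by \cite[Thm.~3.1]{Zhu}. The codimension is therefore $\dim X_\mu(b)+\mathrm{def}(b)$.

By Step 1, a component with generic isocrystal $b$ has dimension at most $16-\mathrm{def}(b)$. It has dimension $16$, so $\mathrm{def}(b)=0$. Since $\sH$ is split and $\mu$ is minuscule, $b$ is ordinary. In that case $\dim X_\mu(b)=0$, so $p_1$ is finite over the ordinary locus, and the claim follows.

\smallskip\noindent\textbf{Step 3. Ordinary points.}
Let $x\in\cS(\Fb_q)$ be ordinary, and let $\tilde x$ be a point of the full tower above its canonical lift. For $g\in\sH(\Q_q)$, let $\phi(g)\in\cS(\Fb_q)$ be the reduction of $\tilde xg$. Over $\hat\cO_{\cS,x}$ each $\cC$ is finite, hence a disjoint union of local schemes. So $\phi$ is left invariant under the monodromy group in (M3).

Comparing Hodge--Tate cocharacters shows that the cocharacter of the special point $\tilde x$ is $\nu^{\pm1}$. The reciprocity law then gives $\phi(\nu(q)^{\pm1}g)=\mathrm{Fr}\,\phi(g)$, with a sign that depends only on conventions. So the stabilizer of $\phi$ is normalized by $\nu(q)$, and therefore contains all of $N(\Q_q)$.

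Translation by $\nu(q)^{\pm1}$ on $\Z[1/q][N(\Q_q)\backslash\sH(\Q_q)/\sK_v]$ is a root of a polynomial $Q_v=\sum T_iX^i$ with Satake transform $\det(X-q^{\pm8}r')$; see \cite[3.4]{Bul} or \cite[\S2]{Lee}. Thus the cycle $\sum\mathrm{Fr}^i\circ T_i$ on the square of the special fiber has zero fiber over a general ordinary point. By Step 2 the cycle is zero.

\smallskip\noindent\textbf{Step 4. Cohomology.}
Cycle classes commute with specialization. So $Q_v(\Frob_w)$ vanishes on cohomology with coefficients $\Z/p^n$, at every level that is maximal at $q$. By the Hochschild--Serre spectral sequence, its $33$rd power vanishes with coefficients in an automorphic local system modulo $p^n$, for every $n$. Finally, Frobenius has eigenvalue $q^{16}$ on the trivial representation in $H^{32}$, whose Satake eigenvalues are $q^j$ with $|j|\le8$. So the exponent is $+8$.
\end{proof}

\subsection{Galois modules attached to Steinberg points}

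Now $F$ is arbitrary again.

\begin{proposition}\label{prop:module}
Let $E$ be a CM field whose maximal totally real subfield $F_1$ is different from $\Q$ and is either $F$ or a quadratic extension of $F$. There is a finite set $S_E$ of places of $E$, containing those above $S$, with the following property.

For each Steinberg point $x$ of generic weight $\lambda$ and each $\tau:E\to\Qb$, there is a continuous semisimple representation $M$ of $\Gamma_E$, unramified outside $S_E$ and of dimension $27m>0$, such that:
\begin{enumerate}
\item if $w\notin S_E$ has degree one and lies over $v$, each eigenvalue of $\Frob_w$ is a root of $x(P_v)$;
\item $M$ is de Rham, and its $\tau$-Hodge--Tate weights are the weights of $r\circ(\lambda_\tau+\delta)$, each repeated $m$ times;
\item if $F_1=F$ and $p$ is large in terms of $E$, then $M$ is crystalline at the places above $p$ that do not lie over $u$.
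\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:transfer} in case (d) if $F_1\ne F$, and then in case (c) over $F_1$. We obtain $\Pi$, Steinberg at a place that we still call $u$. The sets $S_1$ and the place $v_1$ can be chosen independently of $x$. In the situation of (3) we choose them to avoid the other places above $p$.

Let $M$ be the semisimplification of the eigenspace for the Hecke character of $\Pi$ in
$$\mathrm{Hom}_{H_\tau(F_{1,u})}\big(\St,\,H^{16}(\Sh_{\sK^u,\overline E},\mathcal V_\lambda)(8)\big),$$
where $\mathcal V_\lambda$ is the local system of weight $\lambda$. By Matsushima's formula and Lemma \ref{lem:JL}, each of the $27$ discrete series contributes the same dimension $m>0$. Their Hodge degrees are $8$ plus the pairings of $\lambda_\tau+\delta$ with the weights of $r'$. So (2) follows from the de Rham comparison theorem for automorphic local systems \cite{DLLZ,LLZ}. Unramifiedness outside a fixed set follows from (M1), and (1) from Proposition \ref{prop:ES}.

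For (3), apply (M1) with $q=p$ at a place $w\nmid u$. The cocharacter is then trivial on the factor at $u$. The aperture for that factor is an \'etale torsor, so the covers given by level structure at $u$ extend to finite \'etale covers of $\cS$. The cohomology of a crystalline local system on a smooth proper model is crystalline \cite{Fal}.
\end{proof}

\section{Construction of Galois representations}\label{s:galois}

\subsection{The representation of dimension $27$}

Let $E$ be as in Proposition \ref{prop:module}. There are finitely many continuous maps $\Gamma_E\to\mathfrak S_{25}$ unramified outside $S_E$. Choose finitely many places $w_i\notin S_E$ of degree one such that each nontrivial map is nontrivial on some $\Frob_{w_i}$.

At the place of $F$ below $w_i$, consider the Hecke operator with Satake transform $\prod(\alpha-\zeta\alpha')$. Here $\alpha,\alpha'$ run over the weights of $r$, and $\zeta\ne1$ over the roots of unity of order at most $25$. Let $h_E\in\T$ be the product of these operators. We call $x$ \emph{good for $E$} if it is a Steinberg point of generic weight with $x(h_E)\ne0$. By Proposition \ref{prop:density}, no nonzero element of $\T$ vanishes at all good points.

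\begin{lemma}\label{lem:isotypic}
If $x$ is good, then $M\simeq M_0^m$ with $\dim M_0=27$. Every element of $\Gamma_E$ has the eigenvalue $1$ at least three times on $M_0$. For a set of $w$ of density one, $\Frob_w$ has $25$ distinct eigenvalues on $M_0$ and characteristic polynomial $x(P_v)$.
\end{lemma}

\begin{proof}
Let $\cG$ be the Zariski closure of the image of $\Gamma_E$. By Proposition \ref{prop:module}(1) and Chebotarev's theorem, each element of $\cG$ has at most $25$ distinct eigenvalues. The Hodge--Tate cocharacter factors through $\cG^0$. So a maximal torus $\cT$ has exactly $25$ weights on $M$. The one of Hodge--Tate weight zero has multiplicity $3m$, and the others have multiplicity $m$.

Let $\cN$ be the normalizer in $\cG$ of $\cT$ and of a Borel subgroup containing it. Then $\cN/\cT=\pi_0(\cG)$ permutes the weights, which gives a map $\Gamma_E\to\mathfrak S_{25}$. Suppose that it is nontrivial on $\Frob_{w_i}$. The semisimple part of this element is conjugate into $\cN$ \cite[Thm.~7.5]{Ste}, and it permutes some $l>1$ weight spaces cyclically. It then has two eigenvalues whose ratio has order $l$, contradicting $x(h_E)\ne0$. So $\cN$ fixes every weight.

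Elements of $\cN$ are semisimple. If $z\in\cN$ had two eigenvalues on one weight space, then $zt$ would have at least $26$ for general $t\in\cT$. So $\cN$ acts through $25$ characters, with multiplicities divisible by $m$. The irreducible representations of $\cG$ are classified by highest weights in $X^*(\cN)$. By induction on the dominance order their multiplicities in $M$ are divisible by $m$. This gives $M_0$.

The elements with $25$ distinct eigenvalues form an open set $\Omega\subset\cG$ meeting every component. The complement meets the Galois image in a closed set of measure zero, so $\Frob_w\in\Omega$ for a set of $w$ of density one. For such $w$ of degree one, every root of $x(P_v)$ is an eigenvalue, and in particular $1$ is. By density every element of $\cG$ has the eigenvalue $1$. On each component of $\cN$, one of the $25$ characters is therefore identically $1$. It is trivial on $\cT$, so it is the character of multiplicity $3m$. The remaining assertions follow.
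\end{proof}

We use determinants in the sense of Chenevier \cite{Che}.

\begin{theorem}\label{thm:27}
There are a continuous $27$-dimensional determinant $\Delta$ of $\Gamma_F$ with values in $\T$, unramified at almost all places, and a set $\Sigma$ of places of density one, such that $\Frob_v$ has characteristic polynomial $P_v$ for all $v\in\Sigma$.
\end{theorem}

\begin{proof}
\textbf{Step 1. A determinant of $\Gamma_E$.}
The compact ring $\T$ embeds as a closed subring of $\prod_x\Qb$, where $x$ runs over the good points. The representations $M_0$ define a continuous determinant with values in this product. For finitely many $x$, the Frobenius elements with characteristic polynomial $x(P_v)$ at each of them are dense. By compactness, all characteristic polynomials therefore have coefficients in $\T$. So the determinant descends to a continuous determinant $\Delta_E$ over $\T$ \cite[Cor.~1.14]{Che}.

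Let $\Delta_w$ be its characteristic polynomial at a place $w\notin S_E$ of degree one. We have $(X-1)^3\mid\Delta_w$ and $\Delta_w\mid P_v^{27}$ in $\T[X]$, since this holds at all good points. Choose a good point on each of the finitely many components of $\T$. For a set $\Sigma_E$ of $w$ of density one, $\Delta_w$ has $25$ distinct roots at each chosen point. It then has at least $25$ distinct roots modulo each minimal prime, which forces $\Delta_w=P_v$ there. As $\T$ is reduced, $\Delta_w=P_v$ for $w\in\Sigma_E$.

\smallskip\noindent\textbf{Step 2. Descent to $F$.}
Suppose first that $F\ne\Q$, and let $E$ run over the composita of $F$ with imaginary quadratic fields. Fix any point $x$. By Chebotarev's theorem, the semisimple representations with determinant $x\circ\Delta_E$ are invariant under $\mathrm{Gal}(E/F)$ and agree on composita. Every finite place splits in infinitely many $E$. By the patching lemma \cite{Sor}, they are the restrictions of one continuous semisimple representation $r_x$ of $\Gamma_F$. If $F=\Q$, do this for each real quadratic field $F_1$, and then patch over the fields $F_1$.

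Let $\Sigma$ be the set of places lying below some $\Sigma_E$. It has density one and does not depend on $x$. For $v\in\Sigma$, the characteristic polynomial of $r_x(\Frob_v)$ is $x(P_v)$. Restriction to a single $E$ shows that the $r_x$ are unramified outside a fixed finite set. They assemble into $\Delta$ as in Step 1.
\end{proof}

\subsection{The monodromy group of a component}

Fix a minimal prime $\fp\subset\T$. Let $A_0$ be the closed $\cO$-subalgebra of $\T/\fp$ generated by the values of $\Delta$. It is a complete local Noetherian domain \cite[\S3]{Che}. Let $r_\fp$ be the semisimple representation with determinant $\Delta$ over an algebraic closure of $\mathrm{Frac}\,A_0$. From now on $\cG$ denotes the Zariski closure of its image.

Choose $\gamma_i\in\Gamma_F$ whose images form a basis of the span of $r_\fp(\Gamma_F)$. The element $e=\det(\tr r_\fp(\gamma_i\gamma_j))$ of $A_0$ is nonzero, and
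\begin{equation}\label{eq:continuous}
e\,r_\fp(\gamma)=\sum_ia_i(\gamma)\,r_\fp(\gamma_i)
\end{equation}
with continuous functions $a_i:\Gamma_F\to A_0$. In particular Zariski closed sets have closed preimages in $\Gamma_F$.

\begin{lemma}\label{lem:group}
For $v\in\Sigma$, no nontrivial character of $\hat T$ kills the Satake parameter $c_v$ modulo $\fp$. The group $\cG$ is connected, and after conjugation $r(\hat T)$ is a maximal torus of $\cG$. If $\pi_1(\cG)$ has no quotient of order two, then $\cG$ is conjugate to a subgroup of $r(\hat G)$.
\end{lemma}

\begin{proof}
If $\chi\ne1$ killed $c_v$, the Hecke operator $\prod_{\sigma\in W}(\sigma\chi-1)$ would lie in $\fp$, against Proposition \ref{prop:density}(4). So the eigenvalues of $r_\fp(\Frob_v)$ generate a free abelian group of rank four. The Zariski closure of the group generated by this element is then connected of rank four. These Frobenius elements are dense, so $\cG$ is connected, and all its characteristic polynomials are those of elements of $r(\hat T)$. A diagonal maximal torus of $\cG$ thus lies in the union of the finitely many permutations of $r(\hat T)$, and so equals one of them.

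Let $\Psi$ be the set of roots of $\cG$. The reflection in a root preserves the weights of $r$, so it is a reflection in $W$. All roots and coroots of $F_4$ are primitive in their lattices. Hence $\Psi\subset\Phi$, with the same coroots.

Suppose that $\pi_1(\cG)=X_*(\hat T)/\Z\Psi^\vee$ has no quotient of order two, so that it is finite of odd order. We claim that $\Psi$ is closed in $\Phi$. It is stable under its own reflections, so we need only consider orthogonal short roots $\alpha,\alpha'\in\Psi$. The coroot $(\alpha+\alpha')^\vee=(\alpha^\vee+\alpha'^\vee)/2$ lies in $\Z\Psi^\vee$ because the index is odd. It has minimal length in $X_*(\hat T)$, and the minimal vectors of a root lattice are roots. So $\alpha+\alpha'\in\Psi$.

Consequently $\hat G$ has a connected reductive subgroup with the same root datum as $\cG$. The two $27$-dimensional representations of this group have the same character, so they are isomorphic.
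\end{proof}

\subsection{The parity argument}\label{ss:parity}

\begin{proposition}\label{prop:parity}
Suppose that $p$ is large in terms of $F$, and that $F$ has a place $u'\ne u$ above $p$. Then $\pi_1(\cG)$ has no quotient of order two.
\end{proposition}

\begin{proof}
Put $E=F(\sqrt{-1})$. We take $p$ unramified in $E$, large enough for Theorem \ref{thm:approx}(2) and Proposition \ref{prop:module}(3), and such that
\begin{equation}\label{eq:large}
\eta\,\big(1+|W|^{[F:\Q]}\big)<1 .
\end{equation}
Let $J$ be the set of embeddings $F\to\Qb$ inducing $u'$. Suppose that $\epsilon:\pi_1(\cG)\to\Z/2$ is surjective, and let $\tilde\cG\to\cG$ be the corresponding double cover.

\smallskip\noindent\textbf{Step 1. A family with values in $\cG$.}
After conjugation, $\cG$ is defined and split over $\Q$. Let $A'$ be the normalization of $A_0$ in a finite extension containing the entries of the $r_\fp(\gamma_i)$. Multiply $e$ by a nonzero element of $pA_0$ so that these entries lie in $A'[1/e]$, and so that $A'[1/e]$ is free over $A_0[1/e]$. By \eqref{eq:continuous}, each $\Qb$-point $y$ of $A'[1/e]$ gives a continuous representation $r_y:\Gamma_F\to\cG(\Qb)$. It is semisimple, since the trace form on the span of its image is nondegenerate. So $r_y\simeq r_x$ if $y$ and a point $x$ of $\T/\fp$ agree on $A_0$. We then write $y\mid x$.

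Let $x$ be good for $E$, of weight $\lambda$, and let $y\mid x$. The restriction of $r_x$ to $\Gamma_E$ is the representation $M_0$ of Lemma \ref{lem:isotypic}, for every choice of $\tau$. So $r_y$ is crystalline at $u'$. By genericity its Hodge--Tate cocharacters there have the form
\begin{equation}\label{eq:position}
h_\tau(y)=\sigma_\tau(\lambda_\tau+\delta),\qquad\tau\in J,
\end{equation}
up to the Weyl group $W_\cG$ of $\cG$, for some $\sigma\in W^J$.

\smallskip\noindent\textbf{Step 2. The parity $\sum_{\tau\in J}\epsilon(h_\tau(y))$ does not depend on $x$ or $y$.}
Pull back $\tilde\cG$ along $r_y$ to a central extension of $\Gamma_{F_{u'}}$ by $\{\pm1\}$. If $B$ is a strict henselization of $A'$ at $y$, then $\tilde\cG(B)\to\cG(B)$ is onto with kernel $\{\pm1\}$. So, as an abstract extension, the pullback agrees with the one at the generic point. A subgroup of index two in a finitely generated profinite group is open \cite{NS}, so an abstract splitting is continuous. Thus the existence of a continuous lift of $r_y|_{\Gamma_{F_{u'}}}$ to $\tilde\cG(\Qb)$ does not depend on $y$.

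Let $\cG_1=(\tilde\cG\times\mathbb G_m)/\mu_2$, and let $\chi$ be the character $(g,z)\mapsto z^2$, whose kernel is $\tilde\cG$. A crystalline representation has a crystalline lift through any quotient by a central torus \cite[\S3.2]{Pat}. Let $r_1$ be such a lift to $\cG_1$. A lift to $\tilde\cG$ exists if and only if $\chi\circ r_1$ is a square, that is, trivial on $-1\in F_{u'}^\times$. The character $\chi\circ r_1$ is crystalline, and its Hodge--Tate weights are congruent to the $\epsilon(h_\tau(y))$ modulo $2$. So its value at $-1$ is $(-1)^{\sum\epsilon(h_\tau(y))}$. This proves the claim. Call the common parity $o\in\Z/2$.

\smallskip\noindent\textbf{Step 3. Condition \eqref{eq:position} is linear over $\tilde D(P_{\mathrm{Iw}})$.}
Let $\mathfrak X_0$ and $\mathfrak X'$ be the rigid generic fibers of $A_0$ and $A'$. Compose $r_\fp$ with any algebraic representation of $\cG$. By \eqref{eq:continuous} the result has a stable, finitely generated $A'$-lattice with continuous action. This becomes locally free on a blow-up which is an isomorphism where $e\ne0$. There its Sen polynomial is analytic \cite{Sen}, and the coefficients descend to the normal space $\mathfrak X'$.

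Traces of powers in algebraic representations span the invariant polynomials on $\mathrm{Lie}\,\cG$. Choose generators $f_j$ of the $W_\cG^J$-invariant polynomials on $(X_*(\hat T)\otimes L)^J$. It follows that there are analytic functions $s_j$ on $\mathfrak X'$ with $s_j(y)=f_j(h(y))$ at the points of Step 1. For $\sigma\in W^J$ and large $n$, the expression
$$e^n\,\mathrm{Norm}_{A'/A_0}\Big(\sum_jz_j\big(s_j-f_j(\sigma(\lambda+\delta))\big)\Big)$$
is a polynomial in the variables $z_j$ with coefficients $\Xi_{\sigma,i}\in\cO(\mathfrak X_0)\otimes_L\cP$. For a good point $x$ of weight $\lambda$ with $x(e)\ne0$, they all vanish at $(x,\lambda)$ exactly when some $y\mid x$ satisfies \eqref{eq:position} for this $\sigma$.

The ring $A_0$ is finite over a power series ring $\cO[[t_1,\dots,t_l]]$. So a function on $\mathfrak X_0$ is a finite $A_0$-linear combination of power series in the $t_i$ that converge on the open unit polydisc. Lift the coefficients to $\T$, and lift the $t_i$ to topologically nilpotent elements. Viewed as matrices over $\cO[[P_{\mathrm{Iw}}]]$, the latter have powers with entries in the ideal $(p,b_1,\dots,b_d)$, hence of norm less than one. So the series converge over $D\otimes_{L[[K]]}L[[P_{\mathrm{Iw}}]]$. In this way $\Xi_{\sigma,i}$ gives a matrix over $\tilde D(P_{\mathrm{Iw}})$. It acts by $\Xi_{\sigma,i}(x,\lambda)$ on each eigenspace in $\cA_\lambda$ whose point $x$ kills $\fp$.

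\smallskip\noindent\textbf{Step 4. Counting.}
By Proposition \ref{prop:density} there is a nonzero $T\in\T$ with $T\fp=0$ which is divisible by $h_E$ and by a lift of $e$. Put $\cB_\lambda=T\cA_\lambda$. This is the sum of the eigenspaces with $x(T)\ne0$. Let $\cB_\lambda^\sigma\subset\cB_\lambda$ be the common kernel of the $\Xi_{\sigma,i}$. Its dimension is that of the common kernel of the $T\Xi_{\sigma,i}$ on $\cA_\lambda$, minus that of $\ker T$. By Theorem \ref{thm:approx} and Proposition \ref{prop:density}(1), there are constants $\kappa_\sigma$ with
$$\dim\cB_\lambda^\sigma\approx\kappa_\sigma\dim\cB_\lambda .$$

For generic $\lambda$, every eigensystem in $\cB_\lambda\cap\cA_\lambda^{\St}$ is good. So this space lies in $\sum_\sigma\cB_\lambda^\sigma$ by Step 1. Proposition \ref{prop:density}(2) gives $\sum_\sigma\kappa_\sigma\ge1-\eta$.

On the other hand, fix $\sigma$. As $\epsilon\ne0$, the weights with $\sum_{\tau\in J}\epsilon(\sigma_\tau(\lambda_\tau+\delta))\ne o$ are those in a coset of a sublattice of index two. For generic $\lambda$ in this coset, Step 2 shows that $\cB_\lambda^\sigma\cap\cA_\lambda^{\St}=0$. Proposition \ref{prop:density}(2) now gives $\kappa_\sigma\le\eta$.

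Hence $1-\eta\le|W|^{|J|}\eta$, contradicting \eqref{eq:large}.
\end{proof}

\subsection{Representations with values in $F_4$}

\begin{theorem}\label{thm:main}
Suppose that $p$ is large in terms of $F$, and let $\Sigma$ be as in Theorem \ref{thm:27}. For every point $x$ of $\T$ there is a continuous semisimple representation $\rho_x:\Gamma_F\to\hat G(\Qb)$, unramified at almost all places, such that $\rho_x(\Frob_v)^{\mathrm{ss}}$ is conjugate to $c_v(x)$ for all $v\in\Sigma$. The same holds for continuous $\cO$-algebra maps $\T\to\Fb_p$, with values in $\hat G(\Fb_p)$.
\end{theorem}

\begin{proof}
We use Vinberg's theorem \cite{Vin} that, in characteristic zero, the maps
\begin{equation}\label{eq:vinberg}
\hat G^n/\!/\hat G\longrightarrow\mathrm{GL}_{27}^n/\!/\mathrm{GL}_{27}
\end{equation}
induced by $r$ are finite.

\smallskip\noindent\textbf{Step 1. For every minimal prime $\fp$, the group $\cG$ is conjugate into $r(\hat G)$.}
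If $F$ has two places above $p$, this follows from Proposition \ref{prop:parity} and Lemma \ref{lem:group}. Step 2 then proves the theorem for such $F$, at every tame level.

In general, fix a totally real biquadratic extension of $F$, independently of $p$. If $p$ is unramified in it, then $u$ splits in one of its three quadratic subfields $F_1$. We take $p$ large enough for all three. By Proposition \ref{prop:transfer}, a Steinberg point $x$ of generic weight has a base change to $F_1$. So $r_x|_{\Gamma_{F_1}}$ is conjugate into $r(\hat G)$, by the case already proved.

The group $\cG$ is connected, and the image of $\Gamma_{F_1}$ contains an element whose semisimple part generates a dense subgroup of a maximal torus. So finitely many elements $\gamma_1,\dots,\gamma_n\in\Gamma_{F_1}$ generate a dense subgroup of $\cG$. They define a map from $\mathrm{Spec}(\T/\fp)[1/p]$ to $\mathrm{GL}_{27}^n/\!/\mathrm{GL}_{27}$. It sends the dense set of Steinberg points of generic weight into the closed image of \eqref{eq:vinberg}, hence also the generic point. So $(r_\fp(\gamma_i))$ has the same invariants as a tuple in $\hat G$ with closed orbit. Both tuples generate reductive groups, so they are conjugate.

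\smallskip\noindent\textbf{Step 2. Specialization.}
Choose a minimal prime $\fp\subset\ker x$. By Step 1, $r_\fp\simeq r\circ\rho_\fp$, where $\rho_\fp$ has values in $\hat G$ over an algebraic closure of $\mathrm{Frac}(\T/\fp)$. Let $v\in\Sigma$. The elements $\rho_\fp(\Frob_v)^{\mathrm{ss}}$ and $c_v$ of $\hat T$ take the same set of values on the short roots, and these values generate a free abelian group of rank four. So the two elements differ by an automorphism of the short root system, that is, by an element of $W$.

By \eqref{eq:vinberg}, the $\hat G$-pseudocharacter of $\rho_\fp$ takes values in the integral closure of $(\T/\fp)[1/p]$. Extend $x$ to this ring. By Lafforgue's theorem \cite[Thm.~4.5]{BHKT}, the specialized pseudocharacter comes from a semisimple homomorphism $\rho_x:\Gamma_F\to\hat G(\Qb)$. It has the required Frobenius classes. Moreover $r\circ\rho_x\simeq r_x$ and $r$ is faithful, so $\rho_x$ is continuous and unramified almost everywhere.

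\smallskip\noindent\textbf{Step 3. Reduction modulo $p$.}
A continuous map $\T\to\Fb_p$ factors through a local direct factor of $\T$. That factor has a point $x$ by Proposition \ref{prop:density}(2), and a Galois conjugate of $x$ lifts the given map. The representation $\rho_x$ can be conjugated into $\hat G(\overline\Z_p)$ \cite[Thm.~4.8]{BHKT}. The semisimplification of its reduction has the required properties.
\end{proof}

\end{document}
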